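\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\newtheorem{definition}[thm]{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\U}{U}
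\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\FI}{FI}

\begin{document}

\title{The eighth moment theorem: a converse to representation stability for compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Inner products of character polynomials stabilize along the symmetric groups, the finite classical groups and the compact classical groups. Gadish asked what structure lies behind such stabilization, gave sufficient conditions for it, and suggested that the theory might reach compact groups. We find conditions that are both necessary and sufficient for these inner products to stay bounded, for arbitrary representations of arbitrary compact groups.

A single inner product decides the matter. If the character of a compact group satisfies $\int|\chi|^8\leq C$, then $\int|\chi|^{2m}\leq c^{m^2}$ for all $m$, where $c$ depends only on $C$. Both the exponent $8$ and the growth rate are optimal. Moreover, the representation is assembled in a bounded number of steps from the three families above and from Heisenberg groups. This extends the orbit bound of Cherlin--Hrushovski from permutation groups to linear groups, and it determines when a sequence of compact groups has a Deligne-style interpolation category.
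\end{abstract}

\section{Introduction}
Theorems on representation stability usually start from a well-behaved sequence of groups and conclude that multiplicities stabilize. This paper goes in the opposite direction. We assume that one multiplicity stays bounded, with no relation at all between the groups, and deduce that every other multiplicity stays bounded and that the groups are built out of the familiar examples.

\subsection{Motivation}
Church--Ellenberg--Farb \cite{CEF} showed that the $S_n$-inner product of two polynomials in the cycle-counting functions is eventually independent of $n$. Gadish \cite{Ga} argued that this fact is the source of representation stability, and proved its analog for the automorphism groups of every category of $\FI$ type. The fact itself can be formulated without a category.

\begin{definition}[\textbf{Character polynomials and moments}]
Let $V\neq0$ be a finite-dimensional unitary representation of a compact group $G$, possibly finite. A \emph{character polynomial} is a polynomial in the class functions $X_j(g)=\Tr(g^j\mid V)$ and their complex conjugates. The \emph{moments} of $V$ are the inner products
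\[
M_{2m}(G,V)=\langle X_1^m,X_1^m\rangle_G=\int_G|\chi_V|^{2m}=\dim\End_G(V^{\otimes m}).
\]
\end{definition}

For $S_n$ acting on $\C^n$ one recovers the usual ring of character polynomials. Inner products also stabilize for $\GL_n(\F_q)$ acting on functions on $\F_q^n$ with $q$ fixed \cite{Ga}, and for $\U(n)$ acting on $\C^n$ \cite{DS}. They do not stabilize for $\GL_2(\F_q)$ acting on functions on $\F_q^2$ as $q$ grows.

\begin{question}\label{q:main}
For which families of pairs $(G,V)$ do the inner products of character polynomials remain bounded?
\end{question}

Bounded inner products become constant along a subsequence (Corollary \ref{cor:stab}). Question \ref{q:main} therefore asks where a theory of representation stability can exist.

\subsection{Earlier work}
Two special cases have been studied in depth.
\begin{enumerate}
\item For a permutation representation, the moments count orbits on tuples. Kantor--Liebeck--Macpherson \cite{KLM} classified the large primitive groups with few orbits on $5$-tuples. Cherlin--Hrushovski \cite{CH} then developed the structure theory of finite structures with few orbits on $4$-tuples, including a bound of the form $c^{m^2}$ on the number of orbits on $m$-tuples.
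\item For linear groups, Larsen's alternative \cite{Ka} concerns groups whose moments take the \emph{smallest possible} value. Guralnick--Tiep \cite{GT} proved Larsen's eighth moment conjecture: if $\dim V\geq5$ and a closed subgroup $G\leq \U(V)$ has $M_8(G,V)=24$, then $G$ contains $\operatorname{SU}(V)$.
\end{enumerate}
We allow an arbitrary compact group, an arbitrary representation and an arbitrary bound.

\subsection{The main theorems}

\begin{thmx}[\textbf{The eighth moment controls all moments}]\label{thm:A}
For every $C$ there exists $c$ with the following property. If $V$ is a representation of a compact group $G$ and $M_8(G,V)\leq C$, then
\[
M_{2m}(G,V)\leq c^{m^2}\qquad\text{for all }m\geq1.
\]
\end{thmx}

The constant $c$ depends neither on $G$ nor on $\dim V$. The theorem fails with $M_6$ in place of $M_8$, and $m^2$ cannot be replaced by a function of slower growth (see \S\ref{sec:examples}).

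We can also say what the representations in Theorem \ref{thm:A} are. Their building blocks are the following.

\begin{definition}[\textbf{Standard groups}]
The \emph{$c$-standard groups}, and their \emph{natural representations} $\Nat$, are:
\begin{enumerate}
\item the alternating groups $A_d$, with $\Nat=\C^d$;
\item the groups $\operatorname{SL}_d(q)$, $\operatorname{SU}_d(q)$, $\operatorname{Sp}_d(q)$, $\Omega^\epsilon_d(q)$ for $q\leq c$, with $\Nat$ the permutation representation on the vectors of the defining module;
\item the compact groups $\operatorname{SU}(d)$, $\operatorname{SO}(d)$, $\operatorname{Sp}(d)$, with $\Nat$ the sum of the defining representation and its dual.
\end{enumerate}
\end{definition}

\begin{definition}[\textbf{Elementary representations}]\label{def:elem}
A projective unitary representation $W$ of a compact group, with image $\bar H\leq\PU(W)$, is \emph{$c$-elementary} if one of the following holds.
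\begin{enumerate}
\item $\dim W\leq c$.
\item (Heisenberg type.) $\bar H$ has an elementary abelian normal subgroup $A$ which is irreducible on $W$, and $\bar H$ has at most $c$ orbits on $A\times A$.
\item (Simple type.) $\bar H$ has a normal subgroup $S_1\times\dots\times S_t$, with $t\leq c$, which is irreducible on $W=W_1\otimes\dots\otimes W_t$. Each $S_i$ is the simple quotient of a $c$-standard group, and for this group $\End(W_i)$ embeds in $(\C\oplus\Nat)^{\otimes c}$.
\end{enumerate}
\end{definition}

\begin{thmx}[\textbf{Structure of representations with bounded moments}]\label{thm:B}
For every $C$ there exists $c$ such that the following hold whenever $G\leq\U(V)$ is closed and $M_8(G,V)\leq C$.
\begin{enumerate}
\item $V$ is a direct sum of at most $c$ representations of the form
\[
\Ind_H^G(W_1\otimes\dots\otimes W_s),\qquad s\leq c,
\]
where the $W_i$ are $c$-elementary projective representations of $H$, and $G/H$ is a finite set with at most $c$ orbits of $G$ on $4$-tuples.
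\item The nonabelian simple composition factors of $G$, finite or connected, fall into at most $c$ isomorphism types. Each of them is finite of order at most $c$, or connected of dimension at most $c$, or the simple quotient of a $c$-standard group.
\end{enumerate}
Conversely, if $V$ has the form (1), then $M_8(G,V)$ is bounded in terms of $c$.
\end{thmx}

The finite sets $G/H$ appearing here are taken apart in \S\ref{sec:perm}, and they are built from the finite standard groups.

The proofs use the classification of finite simple groups, and we do not make the constants explicit. The reduction to almost simple groups follows the pattern of Aschbacher \cite{As} and O'Nan--Scott, as do the arguments of \cite{KLM} and \cite{GT}. Three observations carry our proof. First, H\"older's inequality transports moment bounds through each reduction, so we never have to know how the pieces of $G$ are glued together. Second, for an almost simple group a bound on $M_4$ places $\End(V)$ inside a bounded tensor power of the permutation representation on a small conjugacy class. Third, a count of double cosets shows that $M_4$ grows with the field of definition. No character tables or character estimates are needed.

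\subsection{Application 1: Stabilization of inner products}

\begin{cor}[\textbf{One inner product suffices}]\label{cor:stab}
Let $(G_n,V_n)$ be any sequence of representations of compact groups for which $\langle X_1^4,X_1^4\rangle_{G_n}$ is bounded. There is a subsequence along which $\langle P,Q\rangle_{G_n}$ is eventually constant for every pair of character polynomials $P,Q$.
\end{cor}

By \cite[\S4]{Ga}, the values of a free module over a category of $\FI$ type have bounded eighth moment. Theorem \ref{thm:B} thus restricts the groups that can act on such a module. The same restriction applies to any other system of axioms that yields stable inner products.

\subsection{Application 2: Interpolation categories}
Fix a nonprincipal ultrafilter on $\mathbb N$. A sequence $(G_n,V_n)$ defines an object $\mathbf V$ in the ultraproduct of the categories $\operatorname{Rep}(G_n)$, which is linear over the ultrapower of $\C$. Let $\mathcal T$ be the full subcategory that $\mathbf V$ generates under sums, summands, duals and tensor products. This is one construction of Deligne's categories $\operatorname{Rep}(\GL_t)$ and $\operatorname{Rep}(S_t)$ for transcendental $t$ (see \cite{De,Ha}). In general the morphism spaces of $\mathcal T$ are infinite-dimensional.

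\begin{cor}[\textbf{Criterion for interpolation}]\label{cor:interp}
If $\End(\mathbf V^{\otimes4})$ is finite-dimensional, then $\mathcal T$ is a semisimple tensor category with finite-dimensional morphism spaces. In that case every object $\mathbf X$ satisfies $\dim\End(\mathbf X^{\otimes m})\leq c^{m^2}$ for some $c=c(\mathbf X)$.
\end{cor}

In particular, a tensor category of faster growth is never an interpolation of compact groups in this sense.

\subsection{Application 3: Finite length in the limit}
The next statement plays the role of the Noetherian property for a tower of groups.

\begin{cor}[\textbf{Tensor powers have finite length}]\label{cor:length}
Let $G_1\leq G_2\leq\cdots$ be compact groups with compatible representations $V_1\subseteq V_2\subseteq\cdots$, and suppose that $M_8(G_n,V_n)$ is bounded. Then there is $c$ such that $(\bigcup V_n)^{\otimes m}$ has length at most $c^{m^2}$ as a representation of $\bigcup G_n$, for all $m$.
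\end{cor}

\section{Preliminaries}\label{sec:prelim}
Each statement below has a hypothesis involving a constant $C$. We call a quantity \emph{bounded} if it is at most a function of $C$. Subgroups are closed, and integrals are taken against Haar probability measure.

For a projective representation $W$, the function $|\chi_W|$ is well defined, since its square is the character of $\End(W)$. Hence so are the moments, and
\[
M_{2m}(G,W)=\dim\big(\End(W)^{\otimes m}\big)^G.
\]
They are nondecreasing in $m$, and do not change when scalars are adjoined to $G$. The number of irreducible summands of $W$ is at most $M_2$, and that of $\End(W)$ is at most $M_4$.

For a finite $G$-set $\Omega$ we write $\fix_\Omega$ for the permutation character. The number of orbits on $\Omega^m$ is $N_m(G,\Omega)=\int_G\fix_\Omega^m$.

\subsection{Tame representations}

\begin{definition}[\textbf{Tameness}]
A function $f$ on $G$ is \emph{tame} if there is a bounded $c$ such that $\int_G|f|^m\leq c^{m^2}$ for all $m\geq1$. A representation, possibly projective, or a finite $G$-set is tame if its character is.
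\end{definition}

It is enough to check even $m$. Theorem \ref{thm:A} says that a representation with $M_8\leq C$ is tame.

\begin{lem}[\textbf{Closure properties}]\label{lem:closure}
\leavevmode
\begin{enumerate}
\item Sums and products of a bounded number of tame functions are tame.
\item Subquotients of tame representations are tame.
\item If $H\leq G$ has index $i$, then $M_{2m}(G,V)\leq M_{2m}(H,V)\leq i\,M_{2m}(G,V)$, and likewise for $N_m$. In particular tameness passes from any subgroup to $G$, and from $G$ to subgroups of bounded index.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from the inequalities of Minkowski and H\"older. Part (2) and the first inequality in (3) hold because moments are dimensions of spaces of invariants. For the second inequality, restrict the integral to $H$.
\end{proof}

We use this lemma without further comment. The next one allows the index to be unbounded.

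\begin{lem}[\textbf{Induction}]\label{lem:ind}
Let $\Omega=G/H$ be finite and let $V=\Ind_H^GW$, with $W\neq 0$.
\begin{enumerate}
\item Both $N_k(G,\Omega)$ and $M_{2k}(H,W)$ are at most $M_{2k}(G,V)$.
\item If $\Omega$ and $W$ are tame, then so is $V$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $V=\bigoplus_{\omega\in\Omega}W_\omega$. The representation $V^{\otimes k}$ is a direct sum of nonzero subrepresentations indexed by the orbits on $\Omega^k$. The one indexed by the diagonal is $\Ind_H^G(W^{\otimes k})$, whose endomorphism ring contains $\End_H(W^{\otimes k})$. This proves (1).

For (2), only the fixed points of $g$ contribute to its trace, so
\[
|\chi_V(g)|^m\leq\fix_\Omega(g)^{m-1}\sum_{\omega:\,g\omega=\omega}|\Tr(g\mid W_\omega)|^m.
\]
Each point stabilizer is conjugate to $H$ and has measure $1/|\Omega|$. Integrating and applying Cauchy--Schwarz,
\[
\int_G|\chi_V|^m\leq\int_H\fix_\Omega^{m-1}|\chi_W|^m\leq N_{2m-2}(H,\Omega)^{1/2}\,M_{2m}(H,W)^{1/2}.
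\]
Finally, $N_{2m-2}(H,\Omega)=N_{2m-1}(G,\Omega)$.
\end{proof}

\begin{lem}[\textbf{The standard examples}]\label{lem:nat}
The natural representation of a $C$-standard group is tame.
\end{lem}
\begin{proof}
The group $A_d$ has at most $2m^m$ orbits on $m$-tuples.

Consider a finite classical group, whose defining module is over a field of order $Q\leq q^2$. By Witt's theorem, the orbit of an $m$-tuple of vectors under the full isometry group is determined by the linear relations among the vectors and by the pullback of the form to $\F_Q^m$. There are at most $Q^{2m^2}$ possibilities. The standard group has bounded index in the isometry group. (In even characteristic we regard odd-dimensional orthogonal groups as symplectic groups.)

For the defining representation of a compact classical group, the first fundamental theorem of invariant theory gives $M_{2m}\leq2\,(2m-1)!!$.
\end{proof}

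\subsection{Facts about finite simple groups}
Apart from finitely many exceptions, a nonabelian finite simple group is alternating or of Lie type. In the second case we write $q=p^f$ for the order of the field of definition, so that $\operatorname{PSU}_d(q)$ is defined over $\F_q$, and $\ell$ for the rank of the ambient algebraic group. The following standard properties can be found in \cite[Chapters 2, 3 and 6]{GLS}.

\begin{fact}[\textbf{Root subgroups}]\label{fact:root}
Let $S$ be simple of Lie type, outside a finite list. The Schur multiplier of $S$ has order prime to $p$, and the inner-diagonal automorphisms have index at most $6f$ in $\Aut(S)$.

Let $\Gamma\geq S$ be a group of inner-diagonal automorphisms. It has a split $BN$-pair, with torus $T$. Let $A\cong(\F_q,+)$ be the center of the root subgroup of the highest root. Its normalizer $P$ in $\Gamma$ is parabolic and acts on $A$ by scalars, through a character $\theta:P\to\F_q^\times$. One has $\theta(P)=\theta(T)$, and this group has index at most $2$ in $\F_q^\times$.
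\end{fact}

By the Bruhat decomposition, the double cosets in $P\backslash\Gamma/P$ have representatives that normalize $T$. They correspond to orbits of the Weyl group on pairs of roots conjugate to the highest root. Their number is at most an absolute constant $r_0$, because a pair of roots in a classical root system involves at most four coordinates.

We define the \emph{small class} of $S$ to be the class of a $3$-cycle if $S$ is alternating, and the class of a fixed nontrivial element of $A$ if $S$ is of Lie type. For a classical group, the small class consists of the images of unipotent transformations $g$ with $\operatorname{rank}(g-1)\leq2$. So in every Lie type it has $q^{O(\ell)}$ elements.

\begin{fact}[\textbf{Modules of small dimension}]\label{fact:dim}
Let $S$ be a finite simple group outside a finite list. Suppose that a perfect central extension of $S$ has a nontrivial absolutely irreducible module $W$ of dimension $n$ over a finite field $E$.
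\begin{enumerate}
\item If $S=A_d$, then $n\geq d-2$ \cite[Proposition 5.3.7]{KL}.
\item If $S$ is of Lie type and $\operatorname{char}E\neq p$, then $n\geq q^{\delta\ell}$ for an absolute constant $\delta>0$ \cite{LS}.
\item If $S$ is of Lie type and $|E|=p^e$, then $n\geq\max(2,\ell)^{f/e}$. This is a consequence of Steinberg's tensor product theorem \cite[Proposition 5.4.6, Remark 5.4.7]{KL}.
\item If $S$ is classical of sufficiently large rank, $\operatorname{char}E=p$ and $n\leq\ell^2/4$, then over $\bar E$ the module $W$ is the defining module twisted by an automorphism \cite[Proposition 5.4.11]{KL}.
\end{enumerate}
\end{fact}

\section{Almost simple groups}\label{sec:simple}
Here a \emph{simple} group is either a nonabelian finite simple group or a connected compact simple Lie group with trivial center. Its \emph{size} is its order in the first case and its dimension in the second. A group between $S$ and $\Aut(S)$ is \emph{almost simple with socle $S$}. For these groups the fourth moment already suffices.

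Throughout this section $G\leq\U(V)$ contains the scalars, and its image $\bar G$ in $\PU(V)$ is almost simple with socle $S$. We do not assume that $V$ is irreducible. Let $N$ be the preimage of $S$ in $G$ and let $L=[N,N]$. Then $L$ is a perfect central extension of $S$.

\begin{lem}[\textbf{The fourth moment detects the field}]\label{lem:field}
If $S$ is of Lie type over $\F_q$, outside a finite list, then
\[
M_4(G,V)\geq\frac{q-1}{12\,r_0\log_2q}.
\]
\end{lem}
\begin{proof}
Let $\Gamma\leq\bar G$ be the subgroup of inner-diagonal automorphisms, and take $A,P,T,\theta$ as in Fact \ref{fact:root}. Put $P'=\ker\theta$ and $h=[P:P']\geq(q-1)/2$. We estimate $M_2(P',V)$ from both sides.

The center of $L$ has order prime to $p$. So $A$ lifts uniquely to a $p$-subgroup of $L$, which is normalized by the preimage of $P$. This subgroup acts nontrivially on $V$, so some nontrivial character of $A$ occurs in $V$. Since $\F_q^\times$ permutes the nontrivial characters of $\F_q$ freely, at least $h$ distinct characters occur. Each of their eigenspaces is preserved by $P'$. Hence
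\begin{equation}\label{eq:lower}
M_2(P',V)\geq h.
\end{equation}

On the other hand, Frobenius reciprocity and Cauchy--Schwarz give
\begin{equation}\label{eq:upper}
M_2(P',V)=\int_\Gamma|\chi_V|^2\fix_{\Gamma/P'}\leq M_4(\Gamma,V)^{1/2}\,|P'\backslash\Gamma/P'|^{1/2}.
\end{equation}
We have $P=P'T=TP'$. If $w$ normalizes $T$, it follows that $PwP=P'TwP'$, which is a union of at most $h$ double cosets of $P'$. Thus $|P'\backslash\Gamma/P'|\leq r_0h$. Now \eqref{eq:lower} and \eqref{eq:upper} give $M_4(\Gamma,V)\geq h/r_0$. The lemma follows because $[\bar G:\Gamma]\leq6\log_2q$.
\end{proof}

\begin{prop}[\textbf{Almost simple groups are tame}]\label{prop:simple}
If $M_4(G,V)\leq C$, then $V$ is tame. Moreover, for a bounded $c$, one of the following holds.
\begin{enumerate}
\item The size of $S$ and the dimension of $V$ are at most $c$.
\item $S$ is the simple quotient of a $c$-standard group, and $\End(W)$ embeds in $(\C\oplus\Nat)^{\otimes c}$ for every irreducible $N$-summand $W$ of $V$.
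\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{lem:field}, if $S$ is of Lie type then its field is bounded. So either $S$ has bounded size, or it is the simple quotient of a $c$-standard group with $c$ bounded. In all cases $\Out(S)$ has bounded order, and therefore $j:=M_4(N,V)$ is bounded. In particular $V$ has at most $j$ irreducible $N$-summands. If $S$ is finite of bounded order, we are in case (1). So we may exclude any fixed finite list of finite groups.

We choose an $S$-stable subspace $F\subseteq\End(V)$ that contains $1$ and generates the same algebra $\mathcal A$ as $N$. If $S$ is connected, let $F$ be the span of $1$ and the Lie algebra of $L$. If $S$ is finite, let $K$ be its small class. The order of an element of $K$ is prime to the order of the center of $L$, so the element has a unique lift to $L$ of the same order. Let $F$ be the span of $1$ and these lifts. It is a quotient of $\C\oplus\C[K]$.

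The products $F\subseteq F^2\subseteq F^3\subseteq\cdots$ are subrepresentations of $\End(V)$, and they increase strictly until they reach $\mathcal A$. But $\End(V)$ has at most $j$ irreducible summands. Therefore
\[
\mathcal A=F^j\ \text{ is a quotient of }\ F^{\otimes j}.
\]
For each irreducible $N$-summand $W$ of $V$, the representation $\End(W)$ is a summand of $\mathcal A$. If $S$ is connected of bounded dimension, this bounds $\dim V$ and we are in case (1).

In the remaining cases we claim that $F$ embeds in $(\C\oplus\Nat)^{\otimes4}$. The adjoint representation of a compact classical group lies in $\Nat^{\otimes2}$. A $3$-cycle is determined by an ordered triple. For a finite classical group with defining module $D$, an operator of rank at most $2$ is determined by a point of $(D\times D^*)^2$, and $D$ and $D^*$ have the same permutation character. This proves the claim, and (2) follows with exponent $4j$.

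By Lemma \ref{lem:nat} each $\End(W)$ is then tame, hence so is each $W$, and hence so is $V$. In case (1) tameness is trivial.
\end{proof}

\section{Linear groups over finite fields}\label{sec:modular}
Vector spaces over finite fields enter twice: through affine permutation groups, and through Heisenberg groups. One statement serves both purposes.

\begin{prop}[\textbf{Few orbits on pairs of vectors}]\label{prop:modular}
Let $V$ be a finite vector space over a prime field and let $H\leq\GL(V)$. If $N_2(H,V)\leq C$, then the $H$-set $V$ is tame.
\end{prop}
\begin{proof}
A set of bounded size is tame, so at each stage we may assume that $|V|$ exceeds any given bounded quantity.

\emph{Step 1: reduction to primitive groups.}
The module $V$ has at most $C$ composition factors, and each has at most $C$ orbits on pairs. The function $\fix_V$ is at most the product of the corresponding functions for the factors. So we may assume that $V$ is irreducible.

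Choose a decomposition $V=V_1\oplus\dots\oplus V_t$ permuted by $H$, with $t$ maximal. The number of nonzero components of a vector is an invariant, so $t\leq C$. The stabilizer of $V_i$ acts on it irreducibly and primitively, with at most $C$ orbits on pairs. The subgroup that preserves every $V_i$ has bounded index, and on it $\fix_V=\prod\fix_{V_i}$. So we may assume that $V$ is primitive.

\emph{Step 2: the field and the tensor factors.}
Let $E\subseteq\End(V)$ be maximal among the subfields normalized by $H$. For $v\neq0$, the orbit of a pair $(v,\lambda v)$ determines $\lambda\in E$ up to Galois conjugacy. Thus $|E|/\log_2|E|\leq C$, and $|E|$ is bounded. We may replace $H$ by $HE^\times$.

Call a subalgebra of $\End_E(V)$ a \emph{factor of degree $a$} if it contains $E$, is normalized by $H$, and is isomorphic to $\operatorname{Mat}_a(E)$. The commutant of a factor is a factor, say of degree $b$, and $V$ becomes the space of $a\times b$ matrices. Matrix rank is $H$-invariant, so $\min(a,b)<C$.

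Write $\End_E(V)$ as a tensor product of factors that are minimal among those of degree greater than $1$. Suppose that they all have degree less than $C$. Then either $\dim_EV<C$, or some product of them has degree between $C$ and $C^2$, in which case $\dim_EV<C^3$. We may therefore assume that one of them, $B=\End_E(W)$, has a commutant $B'$ of degree $b<C$.

The subgroup $H_1=H\cap B$ is the kernel of the action of $H$ on $B'$. It is thus normal of bounded index, and $V\cong W^{\oplus b}$ as an $H_1$-module. So $C':=N_2(H_1,W)$ is bounded, and it suffices to show that $W$ is tame. Put $n=\dim_EW$, which we may assume to be large. Note that
\begin{equation}\label{eq:count}
|E|^n\leq C'\,|H_1|.
\end{equation}

In particular $H_1\neq E^\times$. Choose $N$ with $E^\times<N\leq H_1$ such that $\bar N=N/E^\times$ is a minimal normal subgroup of $H/E^\times$. By Clifford's theorem and primitivity, $V$ is an isotypic semisimple $N$-module, so $N$ generates a simple algebra. The center of this algebra is a field which contains $E$ and is normalized by $H$, so it equals $E$. The algebra is therefore a factor, and by minimality it is $B$. In other words, $N$ is absolutely irreducible on $W$.

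\emph{Step 3: the group $\bar N$ is nonabelian simple.}
Suppose that $\bar N$ is abelian. The center of $N$ is $E^\times$, so representatives of distinct elements of $\bar N$ are eigenvectors for conjugation by $N$, with distinct characters. They span $B$, so $|\bar N|=n^2$. Hence $N$ is generated by $E^\times$ and at most $2\log_2n$ further elements. An element of $H_1$ is determined up to a scalar by its action on these elements. Thus $|H_1|\leq|E|\,(|E|n^2)^{2\log_2n}$, which contradicts \eqref{eq:count} for large $n$.

So $\bar N=S_1\times\dots\times S_t$, where the $S_i$ are nonabelian simple groups permuted transitively by $H$. Their preimages in $N$ commute with one another. They generate semisimple algebras $B_i$ whose centers are central in $B$. So $B=B_1\otimes\dots\otimes B_t$, with $B_i\cong\operatorname{Mat}_a(E)$ and $n=a^t$. The group $H_1$ permutes the $B_i$, and so $|H_1|\leq t!\,|E|^{ta^2}$. If $t\geq3$, this contradicts \eqref{eq:count} for large $n$. If $t=2$, then matrix rank is invariant and $a\leq C'$. Hence $t=1$. Writing $S=\bar N$, we have $S\leq H_1/E^\times\leq\Aut(S)$, and $S$ is large by \eqref{eq:count}.

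\emph{Step 4: the module is the defining one.}
We use the familiar fact that the rank of a permutation group bounds the diameter of its orbital graphs. Let $K\subseteq N$ be the preimage of the set consisting of $1$ and the $\Aut(S)$-conjugates of the small class. The relations
\[
R_j=\{(w,xw): w\in W,\ x\in K^j\}
\]
are $H_1$-invariant, and they increase strictly until they become constant. They are therefore constant from $j=C'$ on. Since $K$ generates $N$, every $N$-orbit on $W$ has at most $|K|^{C'}$ elements. Consequently
\[
|E|^n\leq C'\,|\Out(S)|\,|K|^{C'}.
\]

If $S=A_d$, this makes $n/\log d$ bounded, contradicting Fact \ref{fact:dim}(1). So $S$ is of Lie type, and
\[
n\leq c_1\,\ell\log q
\]
with $c_1$ bounded. By Fact \ref{fact:dim}(2), $E$ has the defining characteristic $p$. Write $|E|=p^e$, where $p$ and $e$ are bounded. If $f\geq e$, then Fact \ref{fact:dim}(3) gives $2^{f/e-1}\leq c_1f\log p$. Hence $f$ and $q$ are bounded.

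It follows that $S$ is classical of large rank and that $n/\ell$ is bounded. By Fact \ref{fact:dim}(4), $W$ is, over $\bar E$, a twist of the defining module $D$. Up to this twist, an element of the classical group has fixed spaces of the same dimension on $W$ and on $D$. So $\fix_W\leq\fix_D^{\,e}$ on this group, and $W$ is tame by Lemma \ref{lem:nat}.
\end{proof}

\section{Permutation groups}\label{sec:perm}
The next bound belongs to the theory of Cherlin--Hrushovski \cite{CH}. It follows quickly from the preceding sections, and we include the proof because Theorem \ref{thm:B}(2) uses its steps.

\begin{prop}[\textbf{Few orbits on quadruples}]\label{prop:perm}
A finite $G$-set $\Omega$ with $N_4(G,\Omega)\leq C$ is tame.
\end{prop}
\begin{proof}
There are at most $C$ orbits on $\Omega$, so we may assume that the action is transitive. Choose a maximal chain of subgroups $G=H_0>H_1>\dots>H_s=G_\omega$. It gives a strictly monotone chain of invariant equivalence relations on $\Omega$, so $s\leq C$. The primitive $H_{i-1}$-set $H_{i-1}/H_i$ is a quotient of the block $H_{i-1}\omega$. Two tuples in this block that are conjugate under $G$ are conjugate under $H_{i-1}$, so the primitive set has at most $C$ orbits on $4$-tuples. Applying Lemma \ref{lem:ind}(2) $s$ times, we reduce to a primitive permutation group $G$.

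Choose a $G$-invariant product structure $\Omega=\Delta^t$, with $t\geq1$ maximal. Hamming distance is invariant, so $t\leq C$. Let $J$ be the group induced on $\Delta$ by the stabilizer of a coordinate, so that $G$ embeds in $J\wr S_t$ acting on $\Delta^t$. Then $J$ is primitive, it preserves no nontrivial product structure, and $N_4(J,\Delta)\leq tC$. The subgroup of $G$ that fixes all coordinates has bounded index, and on it $\fix_\Omega$ is the product of the $t$ permutation characters of the coordinates. So we may assume that $t=1$.

By the O'Nan--Scott theorem \cite[Chapter 4]{Ca}, $G$ is now almost simple, affine or diagonal. If it is almost simple, apply Proposition \ref{prop:simple} to $\C[\Omega]$, whose fourth moment is $N_4(G,\Omega)$. If $G=V\rtimes H$ is affine, then $N_m(G,\Omega)=N_{m-1}(H,V)$ and Proposition \ref{prop:modular} applies.

In the diagonal case, $\Omega$ is the quotient of $S^k$ by the diagonal subgroup, where $S$ is simple and $k\geq2$, and $G_\omega\leq\Aut(S)\times S_k$. The multiplicities of the entries of a $k$-tuple are $G_\omega$-invariant, so $k\leq2C$. Finite simple groups are generated by two elements, so $|\Aut(S)|\leq|S|^2$. Therefore
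\[
C\geq\frac{|\Omega|^3}{|G_\omega|}\geq\frac{|S|}{k!},
\]
and $\Omega$ has bounded size.
\end{proof}

\section{Compact groups}\label{sec:compact}
An irreducible representation $W$ is \emph{primitive} if the group permutes no nontrivial direct sum decomposition of it. It is \emph{tensor indecomposable} if the group normalizes no unital $*$-subalgebra of $\End(W)$ isomorphic to $\operatorname{Mat}_a(\C)$ with $1<a<\dim W$.

\begin{prop}[\textbf{The indecomposable pieces}]\label{prop:pieces}
Let $G\leq\U(W)$ be irreducible, primitive and tensor indecomposable, with $M_8(G,W)\leq C$. Then $W$ is $c$-elementary for a bounded $c$.
\end{prop}
\begin{proof}
Assume that $\dim W>1$ and that $G$ contains the group $Z$ of scalars. Put $\bar G=G/Z$. By Clifford's theorem and primitivity, $W$ is isotypic for every normal subgroup of $G$. By tensor indecomposability, every normal subgroup is then either scalar or irreducible.

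If $\bar G$ is finite, let $\bar N$ be a minimal normal subgroup. Otherwise, the center of $G^\circ$ is $Z$, so that $\bar G^\circ$ is a product of simple groups, and we let $\bar N$ be the product of one $G$-orbit of these. In both cases the preimage $N$ of $\bar N$ is irreducible on $W$.

Suppose first that $A=\bar N$ is elementary abelian. We compare moments with orbits on $A$, as in \cite{GT}. The center of $N$ is $Z$. So the lines of $\End(W)$ spanned by the cosets of $Z$ in $N$ afford distinct characters of $N$, and
\begin{equation}\label{eq:lines}
\End(W)=\bigoplus_{x\in A}\C\tilde x,
\end{equation}
where $\tilde x\in N$ lifts $x$. For $x,y,z\in A$, the tensor
\[
\tilde x\otimes\tilde y\otimes\tilde z\otimes(\tilde x\tilde y\tilde z)^{-1}\in\End(W)^{\otimes4}
\]
does not depend on the lifts. These tensors are linearly independent, and $G$ permutes them. Hence $N_3(G,A)\leq M_8(G,W)\leq C$, and $W$ is of Heisenberg type.

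Otherwise $\bar N=S_1\times\dots\times S_t$, with the simple groups $S_i$ permuted transitively. Their preimages commute, so $W=W_1\otimes\dots\otimes W_t$, and $G$ permutes the algebras $\End(W_i)$. In the decomposition
\[
\End(W)=\bigoplus_{I\subseteq\{1,\dots,t\}}\ \bigotimes_{i\in I}\mathfrak{sl}(W_i)
\]
the group $G$ preserves $|I|$. Thus $t<M_4(G,W)\leq C$.

Let $G_0$ be the subgroup that normalizes every $S_i$. Since $\End(W_i)\subseteq\End(W)$, we have $M_4(G_0,W_i)\leq t!\,C$. The group $S_i$ is perfect and irreducible on $W_i$, so its centralizer in $\PU(W_i)$ is trivial. The image of $G_0$ in $\PU(W_i)$ is therefore almost simple with socle $S_i$. The $W_i$ all have the same dimension, so Proposition \ref{prop:simple} shows that $W$ has bounded dimension or is of simple type.
\end{proof}

\begin{lem}[\textbf{Assembly}]\label{lem:assembly}
A representation of the form in Theorem \ref{thm:B}(1), with $c$ bounded, is tame.
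\end{lem}
\begin{proof}
We first check that a $c$-elementary representation $W$ is tame. This is clear in bounded dimension. In simple type, Lemma \ref{lem:nat} shows that $W$ is tame for the subgroup $S_1\times\dots\times S_t$, hence for the whole group. In Heisenberg type the group permutes the lines in \eqref{eq:lines}, so $|\chi_W|^2\leq\fix_A$, and Proposition \ref{prop:modular} applies.

It follows that $W_1\otimes\dots\otimes W_s$ is tame. The set $G/H$ is tame by Proposition \ref{prop:perm}. So the induced representation is tame by Lemma \ref{lem:ind}(2), and so is a sum of boundedly many of them.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Suppose that $M_8(G,V)\leq C$. Then $V$ has at most $C$ irreducible summands, each with eighth moment at most $C$. Write such a summand as $\Ind_H^GW$, with $H$ of finite index and $\dim W$ minimal. Then $W$ is irreducible and primitive. By Lemma \ref{lem:ind}(1),
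\[
N_4(G,G/H)\leq C\qquad\text{and}\qquad M_8(H,W)\leq C.
\]

Split off a minimal $H$-stable matrix subalgebra of $\End(W)$, pass to its commutant, and repeat. This gives $W=W_1\otimes\dots\otimes W_s$, where the $W_i$ are tensor indecomposable projective representations of $H$, of dimension greater than $1$ unless $\dim W=1$. They are irreducible and primitive because $W$ is. If $\dim W>1$, then $\End(W)$ has at least $2^s$ summands, so $2^s\leq C$. Since $\End(W_i)\subseteq\End(W)$, each $W_i$ has eighth moment at most $C$, and is elementary by Proposition \ref{prop:pieces}.

This proves Theorem \ref{thm:B}(1). Lemma \ref{lem:assembly} now gives both Theorem \ref{thm:A} and the converse statement in Theorem \ref{thm:B}.

For Theorem \ref{thm:B}(2), let $\Sigma(G)$ be the set of isomorphism types of nonabelian simple composition factors of $G$. We have $\Sigma(G)=\Sigma(N)\cup\Sigma(G/N)$ for every normal subgroup $N$. It follows that $\Sigma$ of a subdirect product is the union of the sets $\Sigma$ of its factors. We follow $\Sigma$ through the reductions in \S\S\ref{sec:modular}--\ref{sec:compact}, which are of four kinds.
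\begin{itemize}
\item Passing between a group and a subgroup of bounded index changes $\Sigma$ only by groups of bounded order.
\item A group acting on several orbits, direct summands, composition factors of a module, coordinates or tensor factors is, modulo a solvable normal subgroup, a subdirect product of the groups it induces on them.
\item If a group permutes blocks or summands transitively, the kernel of this action is a subdirect product of copies of a normal subgroup of the group induced on one of them by its stabilizer.
\item In the affine and Heisenberg cases, the kernel of the action on the finite vector space is solvable. In the Heisenberg case it embeds, modulo scalars, in $\Hom(A,\U(1))$.
\end{itemize}
Hence $\Sigma(G)$ consists of groups of bounded order and of members of the sets $\Sigma$ of boundedly many terminal groups. Modulo scalars, each terminal group is of bounded order, or is one of the almost simple groups in Proposition \ref{prop:simple} or in Step 4 of Proposition \ref{prop:modular}. The socles of the latter have bounded index, and they are of bounded size or are quotients of standard groups.
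\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stab}]
A monomial in the $X_j$ and $\bar X_j$ is an integer combination, independent of $n$, of characters of subrepresentations of some $V_n^{\otimes a}\otimes(V_n^*)^{\otimes b}$. So the inner product of two given monomials is an integer, and by Theorem \ref{thm:A} it is bounded independently of $n$. There are countably many pairs of monomials, so a diagonal argument produces the subsequence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:interp}]
The hypothesis says that $M_8(G_n,V_n)$ is bounded on a set in the ultrafilter. By Theorem \ref{thm:A}, the same holds for $\dim\End_{G_n}(Y_n)$ whenever $(Y_n)$ is an object of $\mathcal T$. Such an object is therefore a finite direct sum of sequences of irreducible representations, and Schur's lemma gives the first claim. For the second, apply Theorem \ref{thm:A} to the sequence that represents $\mathbf X$.
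\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:length}]
A finite strict chain of subrepresentations remains strict after intersection with $V_n^{\otimes m}$ for large $n$. Its length is thus at most $M_{2m}(G_n,V_n)$, and Theorem \ref{thm:A} applies.
\end{proof}

\section{Examples: Sharpness of the bounds}\label{sec:examples}

\begin{example}[\textbf{The sixth moment is not enough}]
Let $\Omega$ be the projective line over $\F_q$, with $q\geq3$. Let $G=\U(1)^\Omega\rtimes\operatorname{PGL}_2(\F_q)$ act on $V=\C[\Omega]$ by monomial matrices. Taking invariants under the torus first, we see that $M_6(G,V)$ counts the orbits on pairs of triples in $\Omega$ that are rearrangements of one another. The action on $\Omega$ is $3$-transitive, so there are $5$ orbits on triples and $M_6\leq30$. The cross-ratio and Lemma \ref{lem:ind}(1) give $M_8\geq q-2$. Replacing $\U(1)$ by the group of fourth roots of unity gives finite groups with the same two bounds.
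\end{example}

\begin{example}[\textbf{The growth rate is attained}]
Let $G=\GL_n(\F_2)$ act on $V=\C[\F_2^n]$. The orbit of a $k$-tuple of vectors is determined by its space of linear relations, which is a subspace of $\F_2^k$. So $M_8(G,V)$ is bounded independently of $n$. For $n\geq2m$ every subspace of $\F_2^{2m}$ occurs, and thus $M_{2m}(G,V)\geq2^{m^2}$.
\end{example}

\begin{thebibliography}{KLM}
\bibitem[As]{As} M. Aschbacher, \emph{On the maximal subgroups of the finite classical groups}, Invent. Math. 76 (1984).
\bibitem[Ca]{Ca} P. J. Cameron, \emph{Permutation groups}, London Math. Soc. Student Texts 45, Cambridge University Press, 1999.
\bibitem[CH]{CH} G. Cherlin and E. Hrushovski, \emph{Finite structures with few types}, Annals of Mathematics Studies 152, Princeton University Press, 2003.
\bibitem[CEF]{CEF} T. Church, J. Ellenberg and B. Farb, \emph{Representation stability in cohomology and asymptotics for families of varieties over finite fields}, Contemp. Math. 620 (2014).
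\bibitem[De]{De} P. Deligne, \emph{La cat\'egorie des repr\'esentations du groupe sym\'etrique $S_t$, lorsque $t$ n'est pas un entier naturel}, in Algebraic groups and homogeneous spaces, Tata Inst. Fund. Res., 2007.
\bibitem[DS]{DS} P. Diaconis and M. Shahshahani, \emph{On the eigenvalues of random matrices}, J. Appl. Probab. 31A (1994).
\bibitem[Ga]{Ga} N. Gadish, \emph{Categories of FI type: a unified approach to generalizing representation stability and character polynomials}, J. Algebra 480 (2017); arXiv:1608.02664.
\bibitem[GLS]{GLS} D. Gorenstein, R. Lyons and R. Solomon, \emph{The classification of the finite simple groups, Number 3}, Amer. Math. Soc., 1998.
\bibitem[GT]{GT} R. Guralnick and P. H. Tiep, \emph{Decompositions of small tensor powers and Larsen's conjecture}, Represent. Theory 9 (2005).
\bibitem[Ha]{Ha} N. Harman, \emph{Deligne categories as limits in rank and characteristic}, arXiv:1601.03426.
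\bibitem[KLM]{KLM} W. Kantor, M. Liebeck and H. D. Macpherson, \emph{$\aleph_0$-categorical structures smoothly approximated by finite substructures}, Proc. London Math. Soc. 59 (1989).
\bibitem[Ka]{Ka} N. Katz, \emph{Larsen's alternative, moments, and the monodromy of Lefschetz pencils}, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins University Press, 2004.
\bibitem[KL]{KL} P. Kleidman and M. Liebeck, \emph{The subgroup structure of the finite classical groups}, London Math. Soc. Lecture Note Series 129, Cambridge University Press, 1990.
\bibitem[LS]{LS} V. Landazuri and G. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974).
\end{thebibliography}

\end{document}
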